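# Movable continua are pointed movable, and finite-dimensional shape equivalences are strong

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every movable continuum is pointed movable. We also study when the functor from the ∞-category of pro-spaces to the Artin–Mazur pro-homotopy category detects equivalences. It does so for shapes of finite-dimensional compact spaces, for shapes of compact C-spaces, and for ends of finite-dimensional locally finite complexes. In particular, every weak proper homotopy equivalence between such complexes, assumed connected, is a proper homotopy equivalence. With no restriction on dimension, a pointed map of compact spaces that is a shape equivalence is a pointed shape equivalence. In contrast, the functor does not detect equivalences between arbitrary towers of 4-dimensional complexes. The positive results all come from one finiteness theorem, proved using cohomology with group ring coefficients.

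## 1. Introduction

Let $\mathcal S$ be the ∞-category of spaces and $\mathcal H$ its homotopy category. Barnea, Harpaz and Horel [BHH, Theorem 5.2.1] identified $\mathrm{Pro}(\mathcal S)$ with the ∞-category underlying the strict model structure of Edwards and Hastings [EH1]. This is the setting of strong shape theory and of proper homotopy theory at infinity. Borsuk's shape and the Artin–Mazur étale homotopy type live instead in $\mathrm{Pro}(\mathcal H)$. The two settings are compared by the functor
$$h:\mathrm{Pro}(\mathcal S)\longrightarrow \mathrm{Pro}(\mathcal H).$$
Call a morphism $f$ of pro-spaces an **$h$-isomorphism** if $hf$ is invertible. We address three classical problems about the information retained in $\mathrm{Pro}(\mathcal H)$.

### The problems and previous results

**Problem 1.** *Is every movable continuum pointed movable?*

Movability was introduced by Borsuk [Bo] in 1969, and the survey [Ge] records this problem as unsolved. A movable metric continuum is known to be pointed movable exactly when its fundamental pro-group is Mittag-Leffler (see [MS]). Hastings and Heller [HH] settled the corresponding problem for the smaller class of fundamental absolute neighbourhood retracts. Dydak [Dy] showed that the corresponding statement for 1-movability is false.

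**Problem 2.** *If a pointed map of compact spaces is a shape equivalence, is it a pointed shape equivalence?*

The underlying question about fundamental pro-groups was studied by Dydak and Geoghegan [DG].

**Problem 3** (Edwards–Hastings [EH1], Chapman–Siebenmann [CS]). *Is every $h$-isomorphism an equivalence? In particular, is every shape equivalence a strong shape equivalence, and is every weak proper homotopy equivalence a proper homotopy equivalence?*

Edwards and Hastings [EH1, EH2] proved that an $h$-isomorphism of towers has the same image under $h$ as *some* equivalence. For *pointed* shape equivalences of finite-dimensional continua, a positive answer follows from the Whitehead theorems of shape theory; see [DS] and compare [Me, Theorems 3.6 and 3.9]. A Whitehead theorem needs an isomorphism of fundamental pro-groups as input. An unpointed $h$-isomorphism does not formally provide one, even in bounded dimension, as Theorem D below shows.

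### Results

A *continuum* is a nonempty compact connected Hausdorff space.

**Theorem A.** *Every movable continuum is pointed movable at each of its points.*

Krasinkiewicz proved that a metric continuum with Mittag-Leffler fundamental pro-group has the shape of a locally connected continuum (see [Ge, Theorems 26 and 27]). Hence every movable metric continuum has the shape of a locally connected continuum.

The next theorem uses two definitions.

A map $P\to Q$ has **finite frontier** if it is equivalent to the canonical map from $P$ to a homotopy pushout $P\sqcup_F W$ with $F$ a finite complex. Every map out of a finite complex has finite frontier. So does the inclusion of a subcomplex that omits only finitely many cells. A pro-space is **geometric** if it is represented by an inverse system of CW complexes, each with finitely many components, whose bonding maps have finite frontier. Shapes of compact Hausdorff spaces and ends of connected locally finite complexes are geometric.

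An inverse system $X=(X_j)$ satisfies **condition (C)** if, for every sequence of indices $j_1,j_2,\dots$, there are an integer $t\geq1$, an index $m\ge j_1,\dots,j_t$, and an open cover $X_m=U_1\cup\dots\cup U_t$ such that each map $U_n\to X_{j_n}$ is homotopic to a locally constant map. A $d$-dimensional complex is covered by $d+1$ open sets whose inclusions are homotopic to locally constant maps. So systems of bounded dimension satisfy (C).

**Theorem B.** *Let $f:X\to Y$ be an $h$-isomorphism of pro-spaces, with $X$ geometric.*

*(a) The map $\mathrm{Map}(Y,K)\to\mathrm{Map}(X,K)$ is an equivalence for every truncated space $K$.*

*(b) If $f$ is a morphism of pointed pro-spaces, it is an isomorphism in the pointed pro-homotopy category.*

*(c) If $X$ satisfies (C), then $f$ is an equivalence in $\mathrm{Pro}(\mathcal S)$.*

**Corollary C.**

1. *A pointed map of compact Hausdorff spaces that is a shape equivalence is a pointed shape equivalence.*
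2. *Let $f$ be a map, or a strong shape morphism, of compact Hausdorff spaces. Suppose its source has finite shape dimension or is a C-space. If $f$ is a shape equivalence, it is a strong shape equivalence.*
3. *Every weak proper homotopy equivalence between connected, finite-dimensional, locally finite simplicial complexes is a proper homotopy equivalence.*

C-spaces [AG] are recalled in §7. They include all countable-dimensional compact metric spaces.

**Theorem D.** *There are towers $Z$ of each of the following kinds, with an endomorphism $f$ such that $hf=\mathrm{id}$ but $f$ is not an equivalence.*

1. *The terms of $Z$ are connected 4-dimensional complexes, and the conclusion of Theorem B(a) fails for an aspherical $K$.*
2. *The terms of $Z$ are pointed and simply connected, and $f$ is the identity even in the pointed pro-homotopy category.*

Thus Problems 1 and 2 have positive answers. Problem 3 has a negative answer for general pro-spaces, while both of its geometric forms have positive answers in finite dimensions. I do not know whether (C) can be dropped from Theorem B(c). In particular, Problem 3 is not settled here for arbitrary infinite-dimensional compact spaces or locally finite complexes.

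### Method and credits

The main new ingredient is Theorem 3.1. Its idea is that the compactly supported cohomology of an inverse system of regular covers of finite complexes cannot vanish in the limit. A surviving class is supported on finitely many components at each stage. Since the class is invariant under lifted homotopies, its support restricts the loops along which a free homotopy can drag a base point.

Group ring cohomology appeared in a related setting in Brown and Geoghegan's work on Thompson's group [BG]. Lemma 6.2 is a twisted form of G. W. Whitehead's commutator argument [Wh]. The examples use infinite products of inner automorphisms, a mechanism familiar from the shift of the infinite symmetric group (see [AC]).

## 2. Conventions

We represent a pro-space by an inverse system $X=(X_j,p_{jk})$ over a directed set. The $X_j$ are CW complexes, the maps $p_{jk}:X_k\to X_j$ for $j\le k$ are continuous, and $p_j:X\to X_j$ denotes the projection. We may always restrict to the indices above a given one.

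For a space $K$, we have
$$\mathrm{Map}(X,K)=\operatorname{colim}_j\mathrm{Map}(X_j,K),\qquad [X,K]=\pi_0\mathrm{Map}(X,K).$$
The functor $\mathrm{Map}(X,-)$ preserves finite homotopy limits. A morphism is an equivalence exactly when it induces equivalences on all $\mathrm{Map}(-,K)$. It is an $h$-isomorphism exactly when it induces bijections on all $[-,K]$. The same criteria hold for pointed objects.

For $u:X\to K$ and a map of spaces $E\to K$, put
$$A(u)=\pi_1(\mathrm{Map}(X,K),u),\qquad L(u;E)=\pi_0\,\mathrm{hofib}_u\big(\mathrm{Map}(X,E)\to\mathrm{Map}(X,K)\big).$$
Elements of $A(u)$ are represented by self-homotopies of maps $X_j\to K$ representing $u$. We call the elements of $L(u;E)$ *lifts* of $u$.

The group $A(u)$ acts on $L(u;E)$ by transport. Two lifts lie in the same orbit exactly when they have the same image in $[X,E]$. For the free loop fibration $K^{S^1}\to K$, this is the conjugation action of $A(u)$ on itself.

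## 3. The finiteness theorem

In this section the $X_j$ are nonempty and connected, the bonding maps have finite frontier, and there is a least index $0$.

Let $\tilde X_0\to X_0$ be the universal cover, with deck group $\Gamma$. Let $\tilde X_j\to X_j$ be its pullback, and write $\tilde p_{jk}$ for the induced bonding maps. Put
$$S_j=\pi_0\tilde X_j.$$
This is a transitive $\Gamma$-set. So every $\Gamma$-map $S_m\to S_k$ is surjective and is determined by its value at one point. For a $\Gamma$-map $r:\tilde X_m\to\tilde X_k$, write $\bar r=\pi_0r$.

For $l,m\ge i$, an **$i$-map** is a $\Gamma$-map $r:\tilde X_m\to\tilde X_l$ such that $\tilde p_{il}\,r$ is $\Gamma$-homotopic to $\tilde p_{im}$.

**Theorem 3.1.** *There is an index $i$ with the following property. For every $k\ge i$ there are $l\ge k$ and an integer $d$ such that, for every $m\ge i$, the $i$-maps $r:\tilde X_m\to\tilde X_l$ induce at most $d$ distinct composites*
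$$S_m\xrightarrow{\ \bar r\ }S_l\longrightarrow S_k .$$

*Proof.* Let $\Lambda=\mathbb Z\Gamma$, and let $C_j$ be the singular chain complex of $\tilde X_j$. It is a complex of free $\Lambda$-modules. Chain maps and chain homotopies between these complexes are understood to be $\Lambda$-linear.

A *finite subcomplex* of $C_j$ is one spanned by the $\Gamma$-orbits of finitely many singular simplices and their faces. It is a bounded complex of finitely generated free $\Lambda$-modules. Call a chain map into $C_j$ *small* if it is chain homotopic to a map with image in a finite subcomplex. A composite of chain maps is small if one of its factors is.

**Case 1: for every $k$ there is $l\ge k$ such that $\tilde p_{kl}:C_l\to C_k$ is small.** This is always the case when the $X_j$ are finite complexes.

Let $H_j=H^*\mathrm{Hom}_\Lambda(C_j,\Lambda)$. We first show that
$$\operatorname{colim}_jH_j\ne0.\tag{1}$$
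Suppose not. Induction on the length of $P$ then gives
$$\operatorname{colim}_jH^*\mathrm{Hom}_\Lambda(C_j,P)=0$$
for every bounded complex $P$ of finitely generated free modules. Some $\tilde p_{0l}$ factors, up to chain homotopy, through a finite subcomplex $P\subset C_0$. The map $C_l\to P$ becomes null-homotopic on $C_m$ for some $m\ge l$. Hence $\tilde p_{0m}$ is null-homotopic as a chain map. This is impossible, because it is nonzero on zeroth homology. This proves (1).

Choose $i$ and $c_i\in H_i$ whose image $c_m\in H_m$ is nonzero for every $m\ge i$.

Identify $\mathrm{Hom}_\Lambda(C_j,\Lambda)$ with the integer cochains on $\tilde X_j$ that have finite support on each $\Gamma$-orbit of simplices. For $D\subset S_j$, multiplication by the indicator function $1_D$ is a cochain map, so it acts on $H_j$. Every $\Gamma$-map $\rho$ satisfies
$$\rho^*(1_Dc)=1_{\bar\rho^{-1}D}\,\rho^*c.$$

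Given $k\ge i$, choose $l$ such that $\tilde p_{kl}$ is chain homotopic to a map into a finite subcomplex $P\subset C_k$. Let $\varphi$ be a cocycle representing $c_k$. It is nonzero on only finitely many simplices of $P$. Let $D\subset S_k$ be the finite set of components containing those simplices. The cocycle $(1-1_D)\varphi$ vanishes on $P$, so
$$\tilde p_{kl}^{\,*}\big((1-1_D)c_k\big)=0.\tag{2}$$

Let $r_1,\dots,r_n:\tilde X_m\to\tilde X_l$ be $i$-maps, and put $\rho_a=\tilde p_{kl}r_a$. The definition of an $i$-map gives $\rho_a^*c_k=c_m$. By (2),
$$c_m=1_{\bar\rho_a^{-1}D}\,c_m\qquad(1\le a\le n).$$
Thus $c_m$ is fixed by the indicator function of $\bigcap_a\bar\rho_a^{-1}D$. Since $c_m\neq0$, this intersection contains a point $z$. Each $\bar\rho_a$ is determined by its value $\bar\rho_a(z)\in D$. So at most $d=|D|$ of these maps are distinct.

**Case 2: there is $i$ such that no $\tilde p_{im}$ is small.**

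We show that $l=k$ and $d=1$ work. Precomposing with a bonding map, which is surjective on components, we may assume $m\ge k$. Let $r:\tilde X_m\to\tilde X_k$ be an $i$-map, write $p=\tilde p_{km}$, and suppose that $\bar r\ne\bar p$. Then $\bar r$ and $\bar p$ differ at every point.

Write $X_i\simeq X_k\sqcup_FW$ with $F$ finite. Pulling back the cover gives a Mayer–Vietoris exact triangle
$$C_*(\tilde F)\longrightarrow C_k\oplus C_*(\tilde W)\longrightarrow C_i$$
in the homotopy category of bounded-below complexes of free $\Lambda$-modules. The map $(p-r,0)$ from $C_m$ to the middle term becomes null-homotopic in $C_i$, so it factors through $C_*(\tilde F)$. That complex is chain homotopy equivalent to a bounded complex of finitely generated free modules. Hence $p-r$ is small:
$$p-r=\psi+\partial\eta+\eta\partial,\tag{3}$$
where $\psi$ has image in a finite subcomplex $P\subset C_k$.

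For a graded $\Lambda$-linear map $\theta:C_m\to C_k$, define $\theta'$ as follows. For a simplex $\sigma$, let $\theta'(\sigma)$ be the part of $\theta(\sigma)$ that lies in the same component of $\tilde X_k$ as $p(\sigma)$. Then $\theta'$ is $\Lambda$-linear, the operation $\theta\mapsto\theta'$ is additive, and
$$(\partial\theta)'=\partial\theta',\qquad(\theta\partial)'=\theta'\partial.$$
Moreover $p'=p$, $r'=0$, and $\psi'$ has image in $P$. Applying the operation to (3) shows that $p$ is small. Then $\tilde p_{im}$ is small, a contradiction. ∎

**Corollary 3.2.** *Let $i$ be as in Theorem 3.1, and let $E_i\to X_i$ be the pullback of a covering space of $X_0$. Then every orbit of $A(p_i)$ on $L(p_i;E_i)$ is finite.*

*Proof.* Write $E_i=\tilde X_i\times_\Gamma T$ for a $\Gamma$-set $T$. Then
$$L(p_i;E_i)=\operatorname{colim}_m\mathrm{Hom}_\Gamma(S_m,T).$$
Represent a given element by $s:S_k\to T$ with $k\ge i$, and take $l$ and $d$ from the theorem.

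An element $\omega\in A(p_i)$ is represented by a self-homotopy of $p_{im}$ for some $m\ge l$. Lift it to a $\Gamma$-homotopy starting at $\tilde p_{im}$. The final map again covers $p_{im}$, so it equals $\tilde p_{im}w$ for an automorphism $w$ of the principal bundle $\tilde X_m\to X_m$. Transport along $\omega$ takes $s$ to $s\,\bar p_{km}\,\bar w^{-1}$, and $\tilde p_{lm}w^{-1}$ is an $i$-map.

Any finitely many elements of $A(p_i)$ are represented at a common index $m$. So the orbit of $s$ has at most $d$ elements. ∎

## 4. Proof of Theorem A

An inverse system is **movable** if for each $i$ there is $m\ge i$, called a *movability index* for $i$, such that for every $n\ge i$ there is a map $r:X_m\to X_n$ with $p_{in}r\simeq p_{im}$. A pointed system is **pointed movable** if this holds with pointed maps and pointed homotopies.

A pointed continuum is the limit of an inverse system of pointed connected compact polyhedra. The continuum is movable, or pointed movable, exactly when the system is [MS]. Theorem A is therefore a case of the following statement.

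**Theorem 4.1.** *Let $X$ be an inverse system of pointed connected CW complexes whose bonding maps have finite frontier. If $X$ is movable, then $(\pi_1X_j)$ is Mittag-Leffler and $X$ is pointed movable.*

*Proof.* Fix any index, call it $0$, and restrict to the indices above it. We use the notation of §3. Let $\Gamma_j$ be the image of $\pi_1X_j$ in $\Gamma=\pi_1X_0$, so that $S_j=\Gamma/\Gamma_j$.

Take $i$ from Theorem 3.1, and let $m$ be a movability index for $i$. Apply Theorem 3.1 with $k=m$ to obtain $l$.

Let $n\ge l$. Choose a map $X_m\to X_n$ as in the definition of movability. Lifting the accompanying homotopy, starting from $\tilde p_{im}$, gives an $i$-map $r:\tilde X_m\to\tilde X_n$. Put
$$e=\tilde p_{mn}\,r:\tilde X_m\to\tilde X_m.$$
Then $\tilde p_{im}e$ is $\Gamma$-homotopic to $\tilde p_{im}$. So $\tilde p_{ln}\,r\,e^t$ is an $i$-map for every $t\ge0$, and the composite $S_m\to S_l\to S_m$ that it induces is $\bar e^{\,t+1}$.

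By Theorem 3.1, $\bar e^{\,a}=\bar e^{\,b}$ for some $a<b$. Since $\bar e$ is surjective, $\bar e^{\,b-a}=\mathrm{id}$, so $\bar e$ is bijective. Now $\bar e=\bar p_{mn}\bar r$ and $\bar r$ is surjective. Hence $\bar p_{mn}$ is injective, which means that $\Gamma_n=\Gamma_m$. This holds for all $n\ge l$, and therefore for all $n\ge m$. That is the Mittag-Leffler condition at the index $0$.

The rest is the standard correction of base points. Let $m'$ be a movability index for $m$, and let $n\ge m$. Choose a pointed map $q:X_{m'}\to X_n$ and a free homotopy from $p_{mn}q$ to $p_{mm'}$. The base point traces a loop $\gamma$ in $X_m$. Since $\Gamma_n=\Gamma_m$, some loop $\delta$ in $X_n$ has the same image in $\pi_1X_0$ as $\gamma$.

By homotopy extension, deform $q$ to a pointed map $q'$ while the base point traces $\delta$. Then $p_{0n}q'$ and $p_{0m'}$ are joined by a homotopy in which the base point traces a null-homotopic loop. They are therefore pointed homotopic. The indices $n\ge m$ are cofinal, so $m'$ is a pointed movability index for $0$. ∎

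## 5. Lifts to covering spaces

**Lemma 5.1.** *Let $f:X\to Y$ be an $h$-isomorphism, let $v:Y\to K$, and let $E\to K$ be a map of spaces. For any $s_1,\dots,s_n\in L(vf;E)$ there is $\omega\in A(vf)$ such that every $\omega s_a$ lies in the image of*
$$f^*:L(v;E)\to L(vf;E).$$
*In particular, if $vf$ lifts to $E$, then so does $v$.*

*Proof.* Replacing $E$ by its $n$-fold homotopy fibre power over $K$, we may assume $n=1$. The class of $s_1$ in $[X,E]$ is $tf$ for some $t:Y\to E$. Since $[Y,K]\to[X,K]$ is injective, the projection of $t$ to $K$ is homotopic to $v$. So $t$ defines an element of $L(v;E)$. Now $f^*t$ and $s_1$ have the same image in $[X,E]$, and hence lie in the same orbit. ∎

**Proposition 5.2.** *If, in addition, $X$ is geometric and $E\to K$ is a covering, then $f^*:L(v;E)\to L(vf;E)$ is surjective.*

*Proof.* **Connected case.** Suppose that the $X_j$ are nonempty and connected. Represent $vf$ by a map $u_0:X_0\to K$, and restrict to the indices above $0$. Take $i$ from Theorem 3.1, and put $u_i=u_0p_{0i}$.

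Since $f$ is an $h$-isomorphism, there is $w:Y\to X_i$ with $wf\simeq p_i$, and then $u_iw\simeq v$. The map in question is thus identified with
$$f^*:L(w;u_i^*E)\to L(wf;u_i^*E).$$
By Corollary 3.2, every $A(wf)$-orbit $O$ in the target is finite. Lemma 5.1 gives $\omega\in A(wf)$ such that $\omega O$ lies in the image of $f^*$. But $\omega O=O$, so $f^*$ is surjective.

**General case.** Let $\Theta$ be the profinite set $\lim_j\pi_0X_j$. Its Boolean algebra of clopen subsets is
$$[X,\{0,1\}]\cong[Y,\{0,1\}].$$
A clopen set $D$ therefore determines summands $X_D$ and $Y_D$, the preimages of $1$, and a decomposition $f=f_D\sqcup f_{\Theta\setminus D}$.

Each $f_D$ is an $h$-isomorphism. For a nonempty target space, this holds because a product of two maps of nonempty sets is bijective only if both maps are. For the empty target, note that each of $X_D$ and $Y_D$ maps to it exactly when $D=\emptyset$.

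For $b\in\Theta$, form the cofiltered limits
$$X_b=\lim_{D\ni b}X_D,\qquad Y_b=\lim_{D\ni b}Y_D$$
in $\mathrm{Pro}(\mathcal S)$. Mapping into a space turns these limits into filtered colimits, so $f_b:X_b\to Y_b$ is an $h$-isomorphism.

The pro-space $X_b$ is represented by the system of components of the $X_j$ selected by $b$. Its bonding maps have finite frontier. Indeed, if $Q=P\sqcup_FW$ and $P=P_b\sqcup P'$, split $F=F_b\sqcup F'$ accordingly. Then
$$Q=P_b\sqcup_{F_b}(P'\sqcup_{F'}W),$$
and we may discard everything outside the component of $Q$ that contains the image of $P_b$.

The assignments $D\mapsto L(v|Y_D;E)$ and $D\mapsto L(vf|X_D;E)$ turn finite disjoint unions into products. So they define sheaves on $\Theta$, with stalks $L(v|Y_b;E)$ and $L(vf|X_b;E)$. By the connected case, $f^*$ is surjective on stalks. A global section of the second sheaf therefore has preimages over the members of some finite clopen partition of $\Theta$. These assemble to a global preimage. ∎

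## 6. Proof of Theorem B

Let $f:X\to Y$ be an $h$-isomorphism with $X$ geometric, and fix $v:Y\to K$. Let $\kappa:K\to K_1$ be the 1-truncation. Put
$$A=A(vf),\qquad B=f^*A(v)\subset A,\qquad N=\ker\big(\kappa_*:A\to A(\kappa vf)\big).$$
Every element of $N$ is represented, on some $X_j$, by a self-homotopy in which each point traces a null-homotopic loop.

**Lemma 6.1.** $A=BN$.

*Proof.* The space $K'=K\times_{K_1}K_1^{S^1}$ is a covering of $K$, with fibres $\pi_1(K,x)$. On sets of lifts, the map $K^{S^1}\to K'$ induces $\kappa_*$.

Let $\alpha\in A$. By Proposition 5.2, $\kappa_*\alpha=f^*\beta$ for some $\beta\in L(v;K')$. Regard $\beta$ as a map $Y\to K'$. Then $\beta f$ lifts to $K^{S^1}$, by means of $\alpha$. By Lemma 5.1, $\beta$ lifts as well. This gives $\beta'\in A(v)$ with $\kappa_*\beta'=\beta$, and so $\alpha\in(f^*\beta')N$. ∎

*Proof of Theorem B(b).* Let $K$ be pointed, and consider the evaluation maps from $\mathrm{Map}(Y,K)$ and $\mathrm{Map}(X,K)$ to $K$. The components of these two mapping spaces correspond bijectively. A component contains a pointed map exactly when it evaluates into the base component of $K$.

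If $v$ is pointed, the pointed classes in the component of $v$ form the coset space $\pi_1K/\mathrm{ev}_*A(v)$. Those in the component of $vf$ form $\pi_1K/\mathrm{ev}_*A$. Evaluation kills $N$, so the two subgroups agree by Lemma 6.1. Hence $[Y,K]_*\to[X,K]_*$ is bijective. ∎

Write $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$.

**Lemma 6.2.** *Suppose that $X$ satisfies (C) or that $K$ is truncated. Given $\nu_1,\nu_2,\ldots\in N$, put $\alpha_1=\nu_1$ and $\alpha_{n+1}=[\nu_{n+1},\alpha_n]$. Then $\alpha_t=1$ for some $t$.*

*Proof.* Let $U$ and $V$ be open subsets of a CW complex, and let $\alpha,\beta$ be self-homotopies of a map $U\cup V\to K$. We claim that if $\alpha$ is trivial on $U$ and $\beta$ is trivial on $V$, then $[\alpha,\beta]$ is trivial on $U\cup V$.

The space $U\cup V$ is normal, so it is covered by relatively closed sets $U'\subset U$ and $V'\subset V$. Using Urysohn functions, deform $\alpha$ to be stationary on $U'$ and $\beta$ to be stationary on $V'$. Define
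$$S^1\times S^1\times(U\cup V)\to K,\qquad(a,b,x)\mapsto\begin{cases}\beta(b,x),&x\in U',\\ \alpha(a,x),&x\in V'.\end{cases}$$
This map is continuous and restricts to $\alpha$ and $\beta$ on the two coordinate circles. So $\alpha$ and $\beta$ commute, as claimed.

Represent each $\nu_n$ on some $X_{j_n}$ by a self-homotopy in which every point traces a null-homotopic loop. Its pullback is trivial along any map that is homotopic to a locally constant map.

If (C) holds, we obtain a cover $X_m=U_1\cup\dots\cup U_t$ with $\nu_n$ trivial on $U_n$. By the claim and induction, $\alpha_n$ is trivial on $U_1\cup\dots\cup U_n$. Hence $\alpha_t=1$.

If $K$ is $d$-truncated, choose $m\ge j_1,\dots,j_{d+1}$. Cover the $d$-skeleton of $X_m$ by $d+1$ relatively open sets whose inclusions are homotopic to locally constant maps. The same argument shows that $\alpha_{d+1}$ is trivial on this skeleton. The obstructions to extending its null-homotopy over $X_m$ lie in groups $\pi_qK$ with $q\ge d+2$, which vanish. ∎

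*Proof of Theorem B(a) and (c).* Assume that $K$ is truncated or that $X$ satisfies (C). We first show that $B=A$.

Apply Lemma 5.1 to $K^{S^1}\to K$. It shows that every element of $A$ is conjugate to an element of $B$. Since $A=BN$, the conjugating element can be taken in $N$.

If $B\ne A$, Lemma 6.1 gives an element $\alpha_1\in N\setminus B$. Given $\alpha_n\in N\setminus B$, choose $\nu_{n+1}\in N$ with $\nu_{n+1}\alpha_n\nu_{n+1}^{-1}\in B$. Then
$$\alpha_{n+1}=(\nu_{n+1}\alpha_n\nu_{n+1}^{-1})\,\alpha_n^{-1}$$
again lies in $N\setminus B$. No $\alpha_n$ is trivial, which contradicts Lemma 6.2. So $B=A$.

Thus $f^*:\mathrm{Map}(Y,K)\to\mathrm{Map}(X,K)$ is surjective on $\pi_1$ at every base point. For $n\geq2$, the same holds with $K^{S^{n-1}}$ in place of $K$, since that space is truncated when $K$ is. For any pointed space $M$, the fundamental group of $M^{S^{n-1}}$ at the constant map is naturally $\pi_nM\rtimes\pi_1M$. So $f^*$ is surjective on all homotopy groups.

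Finally, $f^*$ is bijective on $\pi_0$ by hypothesis. It is injective on $\pi_n$ because $[Y,K^{S^n}]\to[X,K^{S^n}]$ is injective, and a freely null-homotopic sphere is trivial in $\pi_n$. Hence $f^*$ is an equivalence. ∎

## 7. Proof of Corollary C

Write a compact Hausdorff space $T$ as the limit of an inverse system $X$ of compact polyhedra. The strong shape of $T$ is the geometric pro-space $X$, and its shape is $hX$ [Ma, MS]. Part (1) is now Theorem B(b).

**Part (2).** By Theorem B(c), it suffices to verify (C). Let $j_1,j_2,\dots$ be given.

Suppose $T$ has shape dimension at most $d$. This means that for each $j$, some $p_{jm}$ factors up to homotopy through a complex of dimension at most $d$. Take $j\ge j_1,\dots,j_{d+1}$. Cover that complex by $d+1$ open sets whose inclusions are homotopic to locally constant maps, and pull this cover back to $X_m$.

Now suppose $T$ is a **C-space**. For compact $T$, this means that for every sequence of open covers $\mathcal U_n$ there are finite families $\mathcal V_1,\dots,\mathcal V_t$ which together cover $T$, where $\mathcal V_n$ consists of pairwise disjoint open sets and refines $\mathcal U_n$.

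Let $\mathcal U_n$ be the pullback of the cover of $X_{j_n}$ by open vertex stars. Shrink the members of the resulting families to closed sets that still cover $T$. By compactness, for sufficiently large $j\ge j_1,\dots,j_t$, the closed sets in each family have pairwise disjoint images in $X_j$. Enlarge the images from the $n$-th family to pairwise disjoint open sets, each mapping into an open star of $X_{j_n}$. Let $W_n$ be their union.

The map $W_n\to X_{j_n}$ is homotopic to a locally constant map. The open set $W_1\cup\dots\cup W_t$ contains the image of $T$, so it contains $p_{jm}(X_m)$ for some $m$. The sets $p_{jm}^{-1}W_n$ verify (C).

**Part (3).** Two proper maps $P\to Q$ are *weakly properly homotopic* if, for each compact $C\subset Q$, they are joined by a homotopy that keeps the complement of some compact subset of $P$ outside $C$. A *weak proper homotopy equivalence* is a proper map with a proper inverse up to this relation.

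Such a map $f:P\to Q$ is a homotopy equivalence. It also induces an $h$-isomorphism $\varepsilon P\to\varepsilon Q$ of ends, where the end is the inverse system of cofinite subcomplexes. The end $\varepsilon P$ is geometric and of bounded dimension. By Theorem B(c), $\varepsilon P\to\varepsilon Q$ is an equivalence.

We finish with the usual compression argument. By proper simplicial approximation and a mapping cylinder, assume that $P$ is a subcomplex of $Q$. Choose cofinite subcomplexes $Q=Q_0\supset Q_1\supset\cdots$ with empty intersection, and put $P_n=P\cap Q_n$.

Since $\varepsilon P\to\varepsilon Q$ is an equivalence, its square with $P_n\to Q_n$ has a diagonal filler in $\mathrm{Pro}(\mathcal S)$. This filler is defined at a finite stage. So for some $m(n)\ge n$, the inclusion $Q_{m(n)}\to Q_n$ is homotopic, relative to $P_{m(n)}$, to a map into $P_n$. We may take $m(0)=0$ because $f$ is a homotopy equivalence.

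Suppose that the identity of $Q$ has been properly deformed, relative to $P$, to a map $g$ that sends the $(k-1)$-skeleton into $P$. For each $k$-simplex $\sigma$ not in $P$, choose $n(\sigma)$ with $g(\sigma)\subset Q_{m(n(\sigma))}$. Since $g$ is proper, we can arrange that $n(\sigma)\to\infty$. Push $g|\sigma$ into $P$, relative to its boundary and within $Q_{n(\sigma)}$.

These homotopies form a proper homotopy on the union of $P$ and the $k$-skeleton. It extends to $Q$ by the proper homotopy extension property. After finitely many steps, we obtain a proper deformation retraction of $Q$ onto $P$. ∎

## 8. Proof of Theorem D

**Lemma 8.1.** *Let $Z$ be a tower, and let $\omega_n\in A(p_n)$ for $n\geq0$. There is $f:Z\to Z$, with $hf=\mathrm{id}$ and $p_0f=p_0$, that has the following property. For every $E\to Z_0$ and every $s$ in the image of $f^*:L(p_0;E)\to L(p_0;E)$, the sequence $\omega_m\cdots\omega_1\omega_0s$ is eventually constant. Here $\omega_n$ acts through its image in $A(p_0)$.*

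*If the tower and the self-homotopies are pointed, then $f$ is pointed and is the identity in the pointed pro-homotopy category.*

*Proof.* We have $\mathrm{Map}(Z,Z)=\operatorname{holim}_n\mathrm{Map}(Z,Z_n)$. A point of this space consists of maps $f_n:Z\to Z_n$ and paths from $p_{n,n+1}f_{n+1}$ to $f_n$. Take $f_n=p_n$, with paths $\omega_n^{-1}$. Then $hf=\mathrm{id}$.

If a lift $t$ is defined on $Z_m$, then $f^*t$ is obtained by composing with $f_m$ and transporting along the chosen paths. Hence
$$f^*t=\omega_0^{-1}\cdots\omega_{m-1}^{-1}\,t$$
for all large $m$, which gives the stated property. In the pointed case, use pointed mapping spaces. ∎

In each example we find a lift $s$ for which this sequence is not eventually constant. We work with simplicial sets.

### 8.1. A 4-dimensional example

**The groups.** Choose distinct primes $\ell_0,\ell_1,\dots$. Put $G_n^m=1$ for $n>m$, and define finite groups
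$$G_n^m=\mathbb F_{\ell_n}[G^m_{n+1}/G^m_{n+2}]\rtimes G^m_{n+1}\qquad(n\le m)$$
by descending induction on $n$. The same induction gives compatible homomorphisms $G_n^m\to G_n^{m+1}$. The colimits over $m$ are countable locally finite groups $G_0\supset G_1\supset\cdots$ satisfying
$$G_n=\mathbb F_{\ell_n}[T_{n+1}]\rtimes G_{n+1},\qquad\text{where }T_n=G_n/G_{n+1}.$$
They have the following properties.

- Orders of elements of $G_n$ involve only the primes $\ell_j$ with $j\ge n$.
- For $j\ge n$ there is a retraction $G_n\to G_j$, whose kernel has no $\ell_j$-torsion.
- Each element of $G_n$ maps trivially to $G_j$ for all large $j$.

Let $o_n\in T_n$ be the trivial coset, and let $g_n\in\mathbb F_{\ell_n}[T_{n+1}]\subset G_n$ be the basis vector $o_{n+1}$. It commutes with $G_{n+2}$ and maps trivially to $G_j$ for $j>n$.

Identify $T_n$ with $\mathbb F_{\ell_n}[T_{n+1}]$. The basis gives a $G_{n+1}$-equivariant embedding $T_{n+1}\subset T_n$ that misses $o_n=0$. Under these embeddings the $o_n$ are distinct points of $T_0$, and
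$$g_no_n=o_{n+1}.\tag{4}$$

**The spaces.** Let $G$ be a countable locally finite group, and let $M$ be a $G$-module on which the orders of all elements of $G$ act invertibly. Writing $G$ as an increasing union of finite groups gives
$$H_q(G;M)=0\quad(q\ge1),\qquad H^q(G;M)=0\quad(q\ge2),\tag{5}$$
the second by the Milnor sequence. So if $G$ acts on a simply connected space whose homotopy groups are such modules, obstruction theory shows that the homotopy fixed point space is nonempty and connected. Replacing a Kan $G$-complex $W$ by $\mathrm{Map}(EG,W)$ turns homotopy fixed points, for every subgroup, into actual fixed points. We make such replacements tacitly.

Let $J_n$ be the join of four copies of $G_n$. It is a 2-connected, 3-dimensional, free $G_n$-complex. Consider the functorial localizations [BK]
$$J_n\to(J_n)_{(\ell_n)}\to(J_n)_{\mathbb Q}.$$
The last space has a $G_n$-fixed point by (5). Let $\Phi_n$ be the homotopy fibre of the second map over that point.

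The $G_n$-space $\Phi_n$ is simply connected, and its homotopy groups are countable $\ell_n$-primary torsion groups. It is therefore acyclic over every field of characteristic other than $\ell_n$. The equivariant maps $\Phi_n\to(J_n)_{(\ell_n)}\leftarrow J_n$ are $\mathbb F_{\ell_n}$-homology equivalences.

By (5) again, $\Phi_n$ has a base point $*$ fixed by $G_{n+1}$, and a path from $*$ to $g_n*$ fixed by $G_{n+2}$.

Let $\Pi_n$ be the weak product of the $\Phi_j$ for $j\ge n$, that is, the union of their finite products. The group $G_n$ acts on it through the retractions $G_n\to G_j$. This is well defined because each element acts trivially on almost all factors. The inclusion $\Pi_{n+1}\subset\Pi_n$ is $G_{n+1}$-equivariant, so we obtain a tower
$$Z_n=(EG_0\times\Pi_n)/G_n,\qquad\pi_1Z_n=G_n.$$

**The endomorphism.** The inclusion $\iota:EG_0\times\Pi_{n+2}\to EG_0\times\Pi_n$ is $G_{n+2}$-homotopic to $g_n\iota$. On the factor $\Phi_n$, use the chosen path. On the later factors, $g_n$ acts trivially. On $EG_0$, any two $G_{n+2}$-equivariant self-maps are equivariantly homotopic.

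Passing to quotients gives a self-homotopy of $p_{n,n+2}$, and hence an element $\omega_n\in A(p_n)$. Let $E\to Z_0$ be the covering with fibre $T_0$. Then
$$L(p_0;E)=\bigcup_mT_0^{G_m},$$
and $\omega_n$, suitably oriented, acts as $g_n$. By (4), the lifts $\omega_m\cdots\omega_0o_0=o_{m+1}$ are all distinct.

The morphism $f$ of Lemma 8.1 is therefore not surjective on $L(p_0;E)$. Since $E$ is pulled back from $BG_1\to BG_0$, the conclusion of Theorem B(a) fails for $K=BG_0$ or $K=BG_1$.

**The dimension.** We claim that $H_q(Z_n;M)=0$ for $q>3$ and every $G_n$-module $M$.

First let $M$ be a vector space over a prime field. If the characteristic is none of the $\ell_j$ with $j\ge n$, then $H_*(Z_n;M)=H_*(G_n;M)$, and (5) applies. If the characteristic is $\ell_j$, then $H_*(Z_n;M)$ is the equivariant homology $H_*^{G_n}(J_j;M)$. The complex $J_j$ is 3-dimensional, and its cell stabilizers equal $\ker(G_n\to G_j)$. So (5) again gives the claim.

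Extensions and filtered colimits give the claim for torsion modules. The sequence $0\to M\to M\otimes\mathbb Q\to M\otimes\mathbb Q/\mathbb Z\to0$ then gives it for torsion-free modules, and hence for all modules.

Since $Z_n$ has countable homotopy groups, it has a countable CW model. Let $C_*$ be the cellular chain complex of the universal cover of that model. By the claim, $\cdots\to C_4\to C_3$ is a free resolution of a flat module. That module is countably presented, so it has projective dimension at most one [Je]. Hence $H^q(Z_n;M)=0$ for $q>4$ and all $M$.

By Wall's theorem [Wa, Theorem E], a connected complex with these vanishing properties is homotopy equivalent to a complex of dimension at most four. Replacing the terms of the tower by such complexes proves Theorem D(1). ∎

### 8.2. A simply connected example

Let $R=\bigoplus_{k\ge0}\tilde{\mathbb Z}[(S^2)^{\wedge k}]$ be the simplicial tensor ring on the pointed sphere $S^2$. Let $I$ be the ideal of summands with $k\ge1$, and let $a:S^2\to I$ be the canonical pointed map.

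Let $G_n$ now be the simplicial group of matrices
$$1+\sum_{i>j\ge n}b_{ij}e_{ij},\qquad b_{ij}\in I\text{ almost all zero},$$
where the $e_{ij}$ are matrix units. This group is connected, so
$$Z_n=(S^2)^n\times BG_n$$
is simply connected. Write $y_0,\dots,y_{n-1}$ for the sphere coordinates. The bonding map $Z_{n+1}\to Z_n$ forgets $y_n$ and includes $G_{n+1}$ in $G_n$.

The subgroup $1+Ie_{n+1,n}$ of $G_n$ is isomorphic to the additive group $I$ and commutes with $G_{n+2}$. This gives a map $BI\times BG_{n+2}\to BG_n$. Using the loop $a(y_n)\in I\simeq\Omega BI$, we obtain a pointed self-homotopy $\omega_n$ of $p_{n,n+2}$.

Let $E\to Z_0=BG_0$ be the bundle whose fibre is the module $M=\bigoplus_{j\ge0}R$ of column vectors. The column $(1,0,0,\dots)$ is fixed by $G_1$, so it defines a lift $s\in L(p_0;E)$. Restriction to the subspaces $(S^2)^m\times *$ gives a map
$$L(p_0;E)\to\operatorname{colim}_m[(S^2)^m,M].$$
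Under this map $\omega_n$, suitably oriented, acts by the matrix $1+a(y_n)e_{n+1,n}$. Hence $\omega_m\cdots\omega_0s$ restricts to
$$\big(1,\ a(y_0),\ a(y_1)a(y_0),\ \dots,\ a(y_m)\cdots a(y_0),\ 0,\ \dots\big).$$

The last nonzero entry is a map $(S^2)^{m+1}\to\tilde{\mathbb Z}[S^{2m+2}]=K(\mathbb Z,2m+2)$ that represents a generator of top cohomology. It remains essential on every larger product of spheres. So the sequence is not eventually constant, and Lemma 8.1 proves Theorem D(2). ∎
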